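\documentclass[12pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{ques}[defi]{Question}
\newtheorem{fact}[defi]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}
\numberwithin{equation}{section}

\newcommand{\ff}{\mathbb F}
\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\erk}{{\rm rk}^{\scriptscriptstyle\exists}}
\newcommand{\pow}[1]{^{(#1)}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uX}{\underline{X}}
\newcommand{\uz}{\underline{z}}
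\newcommand{\uc}{\underline{c}}
\newcommand{\ua}{\underline{a}}
\newcommand{\Yb}{\overline{Y}}
\DeclareMathOperator{\efd}{efd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}

\title[Existential rank of function fields]
{Existential rank of function fields\\in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every diophantine set over a function field of positive characteristic can be defined with three existential quantifiers, and that two do not suffice if the field is finitely generated of transcendence degree at least two over a perfect field. For the latter fields this gives the optimal form of the bound of Daans, Dittmann and Fehm on the existential rank of an intersection.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $K$ be a field. A set $D\subseteq K^n$ is {\em diophantine} if it is defined by an existential formula in the language of rings with parameters from $K$. Daans, Dittmann and Fehm \cite{DDF} measure the complexity of such a set in the following ways.

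\begin{defi}
The {\em existential rank} $\erk_K(D)$ is the least number of quantifiers in an existential formula defining $D$. The {\em essential fibre dimension} $\efd_K(D)$ is the least $e\geq0$ such that $D$ is the image of $X(K)$ under a morphism of $K$-varieties $X\to\Aff^n_K$ with all fibres of dimension at most $e$. The {\em existential rank} $\erk(K)$ of $K$ is the supremum of $\erk_K(D)$ over all $n$ and all diophantine $D\subseteq K^n$.
\end{defi}

Their main result \cite[Theorem 1.4]{DDF} states that if $K$ is finitely generated over a perfect field, then diophantine sets $D_1,D_2\subseteq K^n$ of positive existential rank satisfy
\begin{equation}\label{eq:DDF}
 \erk_K(D_1\cap D_2)\leq\erk_K(D_1)+\erk_K(D_2)-1.
\end{equation}
The difficult case is that of a transcendental extension in positive characteristic. They also prove that global fields have existential rank at least $2$, and ask for the value of $\erk(\ff_p(t))$ \cite[Theorem 1.11, Question 8.17]{DDF}.

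By a {\em function field} we mean a finitely generated transcendental extension of an arbitrary field. In the difficult case of \eqref{eq:DDF} we remove the assumption of perfectness and cap the right hand side by an absolute constant.

\begin{thm}[Corollary \ref{cor:intersection}]\label{intro:intersection}
Let $K$ be a function field of positive characteristic. If $D_1,D_2\subseteq K^n$ are diophantine sets of positive existential rank, then
$$
 \erk_K(D_1\cap D_2)\leq\min\{\erk_K(D_1)+\erk_K(D_2)-1,\;3\}.
$$
\end{thm}

The constant comes from a normal form for diophantine definitions.

\begin{thm}[Theorem \ref{thm:three}]\label{intro:three}
Let $K$ be a function field of characteristic $p>0$, let $q\geq3$ be a power of $p$, and let $t\in K$ be an element which is not a $p$-th power. For every diophantine $D\subseteq K^n$ there are $G,H\in K[X_1,\dots,X_n,Y]$ with
$$
 D=\{\ux\in K^n:\ u^q+tv^q=G(\ux,y)+H(\ux,y)u\ \text{ for some }y,u,v\in K\}.
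$$
In particular, $\erk(K)\leq3$.
\end{thm}

Both hypotheses on $K$ matter: the existential rank is infinite for $\ff_p((t))$ by \cite[Theorem~1.9]{DDF}, and for $\mathbb C(t)$ by a result of Pasten \cite{Pasten} based on work of Koll\'ar \cite{Kollar}. The polynomials $G$ and $H$ are explicit, and it follows that Hilbert's tenth problem over an infinite finitely generated field of positive characteristic is undecidable already for one equation in three unknowns (Corollary~\ref{cor:H10}).

Neither theorem can be improved.

\begin{thm}[Theorem \ref{thm:exact}]\label{intro:exact}
Let $K$ be finitely generated of transcendence degree at least $2$ over a perfect field of positive characteristic. Then $\erk(K)=3$, and the bound in Theorem \ref{intro:intersection} is attained for every pair of ranks in $\{1,2,3\}$.
\end{thm}

To prove this we show that over these fields, a family of curves over affine space with a rational point in every fibre has a rational section (Theorem \ref{thm:section}). The corresponding question over number fields was raised by Graber, Harris, Mazur and Starr \cite{GHMS}.

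For the remaining function fields of positive characteristic, our unconditional result is only that the existential rank is $2$ or $3$. For global function fields, and so for $\ff_p(t)$, a standard conjecture decides between the two values.

\begin{thm}[Theorem \ref{thm:global}]
Let $K$ be a global function field. If Tate--Shafarevich groups of elliptic curves over finite extensions of $K$ are finite, then $\erk(K)=3$.
\end{thm}

Sections \ref{sect:powers} and \ref{sect:three} contain the upper bounds, whose proofs need little beyond the Riemann--Roch theorem. The lower bounds in Sections \ref{sect:curves} to \ref{sect:global} use arithmetic geometry, notably theorems of Szpiro and Ambrosi.

\begin{rem}
The closest earlier result is due to Fehm \cite[Corollary 1.4]{Fehm}, who obtains for each $q$ an unspecified bound $\erk(\ff_q(t))\leq N_q$ from a diophantine definition of $\ff_q[t]$ and a universal diophantine set. See also the work of Pasten and Vidaux \cite{PV} on global function fields, and that of Fehm and Hu \cite{FH} on $\erk(\qq)$. Sun \cite[Theorem 1.2]{Sun} defines the complement of a ring of $S$-integers in a global function field with three quantifiers. We use none of these results.
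\end{rem}

\begin{rem}
Storing many unknowns as sparsely placed digits of a single one is an idea of Matiyasevich and Robinson \cite{MR}. Equations which reproduce themselves after extracting $p$-th roots are familiar from the work of Pheidas \cite{Pheidas91}. The use of derivations to bound heights of points on curves in Section \ref{sect:curves} follows Samuel \cite{Samuel} and Voloch \cite{Voloch}.
\end{rem}

\section{\texorpdfstring{Tuples of $p$-th powers in function fields}{Tuples of p-th powers in function fields}}\label{sect:powers}

\noindent
In this section and the next, $K$ is a function field of characteristic $p>0$. After enlarging the base field, $K$ is finitely generated of transcendence degree one over a field $k$ which is algebraically closed in $K$. A {\em place} is a normalised discrete valuation $v$ of $K$ trivial on $k$, and $\OO_v$ is its valuation ring. We write $K\pow m$ for the set of $m$-th powers in $K$.

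Fix a power $q\geq3$ of $p$ and $t\in K\setminus K\pow p$. Then $t$ has degree $q$ over $K\pow q$, so $1,t,t^2$ are linearly independent over $K\pow q$. A basis $\mathcal B$ of $K$ over $K\pow q$ determines maps $\lambda_b\colon K\to K$ by
$$
 y=\sum_{b\in\mathcal B}\lambda_b(y)^q\,b.
$$
They are additive and satisfy $\lambda_b(a^qy)=a\lambda_b(y)$. Although $\mathcal B$ may be infinite, it can be chosen so that the poles of these maps are uniformly bounded.

\begin{lem}\label{lem:basis}
There are a basis $\mathcal B$ containing $1,t,t^2$, a nonempty finite set $S$ of places and an integer $c\geq1$ such that for all $b\in\mathcal B$ and $y\in K^\times$,
$$
 v(\lambda_b(y))\geq\lfloor v(y)/q\rfloor\ \text{ if }v\notin S,\qquad
 v(\lambda_b(y))\geq\lfloor v(y)/q\rfloor-c\ \text{ if }v\in S.
$$
\end{lem}

\begin{proof}
Write $K=k(\ua)$ for a finite tuple $\ua$ containing $t$. Let $k_1\subseteq k$ be a finite extension of $k\pow q$ over which the ideal of relations of $\ua$ over $k$ is defined, and put $K_1=k_1(\ua)$. Then $K=k\otimes_{k_1}K_1$, and $K_1$ is a finite extension of $K\pow q$. Let $\mathcal B$ consist of the products $ef$, where $e$ runs through a basis of $k/k_1$ containing $1$, and $f$ through a basis of $K_1/K\pow q$ containing $1,t,t^2$.

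For fixed $y\in K$, the sets $\lambda_b(ky)$ all lie in one finite-dimensional $k$-vector space. Indeed, $y$ is a $k$-linear combination of finitely many $y_i\in K_1$, the space $W=\sum_ik_1y_i$ is finite-dimensional over $k\pow q$, and $ky\subseteq\bigoplus_eeW$. Hence $\lambda_{ef}(ky)\subseteq\lambda_f(W)$, and there are only finitely many $f$.

Let $R$ be a finitely generated $k$-subalgebra of $K$. It is a finite module over $k[R\pow q]$, so by the previous paragraph there is a finite-dimensional $k$-vector space $W'$ with $\lambda_b(R)\subseteq RW'$ for all $b$. As $r/s=rs^{q-1}/s^q$, the same holds for every localisation of $R$. Each $\OO_v$ is a localisation of one of two such algebras, namely the integral closures of $k[a]$ and $k[a^{-1}]$ for a fixed $a\in K\setminus k$. So there is one $W'$ with $\lambda_b(\OO_v)\subseteq\OO_vW'$ for all $b$ and $v$. Choose $S$ and $c$ so that elements of $W'$ have poles only in $S$, of order at most $c$. The claim follows by writing $y$ as an element of $\OO_v$ times the $q$-th power of an element of value $\lfloor v(y)/q\rfloor$.
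\end{proof}

We fix such $\mathcal B$, $S$ and $c$. The next lemma provides a polynomial whose values are large compared to those of finitely many given polynomials, and to everything obtained from these by applying the $\lambda_b$.

\begin{lem}\label{lem:large}
For $G_0,\dots,G_{r-1}\in K[X_1,\dots,X_n]$ there is $R\in K[X_1,\dots,X_n]$ such that the following holds for every $\ux\in K^n$. The element $\rho=R(\ux)$ is not in $k$ and has no zero in $S$, and the ring $\OO=\bigcap_{v(\rho)>0}\OO_v$ has a subgroup $L$ which contains all $G_i(\ux)$, is stable under all $\lambda_b$, and satisfies $L\cap\rho\OO=\{0\}$.
\end{lem}

\begin{proof}
By the Riemann--Roch theorem there is $\tau\in K$ with a pole of odd order at each $v\in S$ and no other poles. Put
$$
 Z=\sum_{i=0}^{r-1}(tG_i^q)^{q^i},\qquad R=(Z^2+\tau)^{3c+1}.
$$
Let $z=Z(\ux)$ and $\sigma=z^2+\tau$, and define
$$
 L=\{y\in K: v(y)\geq3c\min\{v(\sigma),0\}\text{ for every place }v\}\subseteq\OO.
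$$
For $v\in S$ we have $v(\sigma)=\min\{2v(z),v(\tau)\}<0$, and at a pole $v\notin S$ of $z$ we have $v(\sigma)=2v(z)$. Thus $\rho$ has a pole at every place in $S$, and $z\in L$.

For integers $a\geq0$ we have $\lfloor-a/q\rfloor\geq-a$, and for $a\geq3c$ we have $\lfloor-a/q\rfloor-c\geq-a$. So $L$ is stable under the $\lambda_b$ by Lemma \ref{lem:basis}. In particular it contains $G_i(\ux)=\lambda_t(\lambda_1^i(z))$, where $\lambda_1^i$ is the $i$-th iterate. Finally, if $y\in L\cap\rho\OO$, then $y/\rho$ has no pole and vanishes at the poles of $\sigma$, so $y=0$.
\end{proof}

In this situation $\OO$ is also stable under the $\lambda_b$, since $\rho$ has no zero in $S$. Moreover, for $y_0,\dots,y_{r-1}\in L$, $y_r\in\OO$ and $e\geq1$,
\begin{equation}\label{eq:independent}
 \sum_{i=0}^r\rho^{ie}y_i=0\quad\Longrightarrow\quad y_0=\dots=y_r=0,
\end{equation}
because the first nonzero one among $y_0,\dots,y_{r-1}$ would lie in $L\cap\rho\OO$.

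\begin{prop}\label{prop:powers}
For all $n,m\geq1$, the set $(K\pow{p^m})^n$ has existential rank at most $1$.
\end{prop}

\begin{proof}
Choose $q\geq p^m$. An element $x$ is a $p^m$-th power if and only if $x^{q/p^m}$ is a $q$-th power, so it suffices to treat $(K\pow q)^n$. Apply Lemma \ref{lem:large} to $X_1,\dots,X_n$. We claim that
$$
 \ux\in(K\pow q)^n\quad\Longleftrightarrow\quad\sum_{i=1}^nR(\ux)^{(i-1)q}x_i\in K\pow q.
$$
One direction is clear. If the sum is a $q$-th power, then $\sum_iR(\ux)^{i-1}\lambda_b(x_i)=0$ for all $b\neq1$, and \eqref{eq:independent} gives $\lambda_b(x_i)=0$ for all $i$ and all $b\neq 1$.
\end{proof}

\begin{cor}\label{cor:efd}
Over $K$, the inequality \eqref{eq:DDF} holds for all diophantine sets of positive existential rank, and every diophantine set $D$ satisfies $\efd_K(D)=\max\{\erk_K(D)-1,0\}$.
\end{cor}

\begin{proof}
By \cite[Corollary 4.21]{DDF}, in any field of characteristic $p$ each of the two statements is equivalent to that of Proposition \ref{prop:powers}.
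\end{proof}

\section{Three existential quantifiers}\label{sect:three}

\noindent
We keep the notation of Section \ref{sect:powers}. One quantifier will be used to store all the unknowns of a diophantine definition, and two more to check all its equations.

\begin{defi}
For $w\in K$ and $j,N\geq0$ put $[w]_j=(tw^q)^{q^j}$ and $\langle w\rangle_j=(t^2w^q)^{q^j}$, and
$$
 A_N=\Big\{\sum_{j=0}^{N-1}[w_j]_j: w_0,\dots,w_{N-1}\in K\Big\},\qquad B_N=A_N+K\pow{q^N}.
$$
We call $[w]_j$ a {\em digit of level $j$}.
\end{defi}

Both $[w]_j$ and $\langle w\rangle_j$ are additive in $w$, so $A_N\subseteq B_N$ are additive groups, with $A_0=\{0\}$ and $B_0=K$. Note that $[w]_j^q=[w]_{j+1}$ and $[w]_j[w']_j=\langle ww'\rangle_j$.

\begin{lem}\label{lem:digits}
Let $0\leq j<N$ and $w,y\in K$.
\begin{enumerate}
\item $y\in B_N$ if and only if $\lambda_1(y)\in B_{N-1}$ and $\lambda_b(y)=0$ for all $b\neq1,t$.
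\item $[w]_jK\pow{q^{j+1}}\subseteq A_N$. In particular, the product of two digits of distinct levels less than $N$ lies in $A_N$.
\item If $\langle w\rangle_j\in B_N$, then $w=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $B_N=\{y^q+tw^q:y\in B_{N-1},w\in K\}$, and (2) because $[w]_ja^{q^{j+1}}=[wa]_j$. In (3), applying (1) $j$ times gives $t^2w^q\in B_{N-j}$, and one more application gives $w=\lambda_{t^2}(t^2w^q)=0$.
\end{proof}

Thus multiplication leads out of $B_N$ only where two digits of the same level meet. We arrange that this happens exactly once in each product.

\begin{prop}\label{prop:coding}
For every diophantine $D\subseteq K^n$ there are $N,r\geq1$ and $G_0,\dots,G_{r-1}\in K[\uX,Y]$ such that for all $\ux\in K^n$:
\begin{enumerate}
\item If $\ux\in D$, then there is $y\in K$ with $G_i(\ux,y)\in A_N$ for all $i$.
\item If there is $y\in K$ with $G_i(\ux,y)\in B_N$ for all $i$, then $\ux\in D$.
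\end{enumerate}
\end{prop}

\begin{proof}
The set $D$ is the projection of the zero set of finitely many polynomials. Introducing new unknowns for subterms, and copies of unknowns, we may assume that $\ux\in D$ if and only if there are $w_1,\dots,w_m\in K$ satisfying a finite system of equations of the three types
$$
 w_a=g(\ux)\ \text{ with }g\in K[\uX],\qquad w_a+w_b=w_e,\qquad w_aw_b=w_e\ \text{ with }a\neq b.
$$
Put $J=2^m$, $N=2J$, $T=[1]_J$ and $Y_a=Y^{q^{J-2^a}}$ for $1\leq a\leq m$. Our list of polynomials consists of $Y$, of $[1]_jY$ for each $0\leq j<N$ not among $2^1,\dots,2^m$, and, for each equation of the system according to its type, of
\begin{equation}\label{eq:list}
 TY_a-\big(t^2g(\uX)^q\big)^{q^J},\qquad T(Y_a+Y_b-Y_e),\qquad Y_aY_b-TY_e.
\end{equation}

Consider any element of the form
\begin{equation}\label{eq:y}
 y=\sum_{a=1}^m[w_a]_{2^a}+z^{q^N}\qquad(w_1,\dots,w_m,z\in K).
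\end{equation}
Then $y_a=Y_a(y)$ is the sum of the digits $[w_{a'}]_{J+2^{a'}-2^a}$ for $1\leq a'\leq m$, whose levels are less than $N$, and of a power of $z^{q^N}$. If $a\neq b$, then $2^{a'}-2^a=2^{b'}-2^b$ holds only for $a'=a$ and $b'=b$. Hence Lemma \ref{lem:digits}(2) gives
$$
 Ty_a\equiv\langle w_a\rangle_J,\qquad y_ay_b\equiv\langle w_aw_b\rangle_J\quad(a\neq b)
$$
modulo $B_N$, and even modulo $A_N$ if $z=0$. In the same sense, the values of the polynomials \eqref{eq:list} at $(\ux,y)$ are congruent to
\begin{equation}\label{eq:errors}
 \langle w_a-g(\ux)\rangle_J,\qquad\langle w_a+w_b-w_e\rangle_J,\qquad\langle w_aw_b-w_e\rangle_J.
\end{equation}

For (1), take a solution of the system and define $y$ by \eqref{eq:y} with $z=0$. The elements \eqref{eq:errors} vanish, and $y$ and the listed products $[1]_jy$ lie in $A_N$.

For (2), we have $y\in B_N$, say $y=\sum_{j<N}[u_j]_j+z^{q^N}$. Since $[1]_jy\equiv\langle u_j\rangle_j$ modulo $A_N$, Lemma \ref{lem:digits}(3) shows that $u_j=0$ unless $j$ is among $2^1,\dots,2^m$. So $y$ has the form \eqref{eq:y}, and the elements \eqref{eq:errors} lie in $B_N$. By Lemma \ref{lem:digits}(3) again, $w_1,\dots,w_m$ solve the system.
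\end{proof}

\begin{prop}\label{prop:descent}
Let $\rho$, $\OO$ and $L$ be as in Lemma \ref{lem:large}, let $g_0,\dots,g_{r-1}\in L$ with $r\geq1$, and let $N\geq0$. Consider the equation
\begin{equation}\label{eq:main}
 U^q+tV^q=\sum_{i=0}^{r-1}\rho^{iq^N}g_i+\rho^{rq^N}U.
\end{equation}
\begin{enumerate}
\item If all $g_i$ lie in $A_N$, then \eqref{eq:main} has a solution in $K$.
\item If \eqref{eq:main} has a solution in $K$, then all $g_i$ lie in $B_N$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $N$. Both parts are trivial for $N=0$. Let $N\geq1$ and $\pi=\rho^{q^{N-1}}$.

(1) Write $g_i=(g_i')^q+th_i^q$ with $g_i'=\lambda_1(g_i)\in A_{N-1}\cap L$. By induction there are $U',V'\in K$ with
$$
 (U')^q+t(V')^q=\sum_i\pi^ig_i'+\pi^rU'.
$$
Let $U$ be the common value of the two sides, and let $V=\sum_i\pi^ih_i+\pi^rV'$. Then
$$
 U^q+tV^q=\sum_i\pi^{iq}g_i+\pi^{rq}\big((U')^q+t(V')^q\big)=\sum_i\pi^{iq}g_i+\pi^{rq}U.
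$$

(2) Let $(U,V)$ be a solution. Applying $\lambda_1$ to \eqref{eq:main} gives
\begin{equation}\label{eq:next}
 U=\sum_i\pi^i\lambda_1(g_i)+\pi^r\lambda_1(U).
\end{equation}
Let $v$ be a zero of $\rho$. If $v(U)<0$, then $v(\lambda_1(U))\geq v(U)$ by Lemma \ref{lem:basis}, so the right hand side of \eqref{eq:next} has value greater than $v(U)$, which is absurd. Thus $U\in\OO$. For $b\neq1,t$, applying $\lambda_b$ to \eqref{eq:main} gives
$$
 0=\sum_i\pi^i\lambda_b(g_i)+\pi^r\lambda_b(U),
$$
so $\lambda_b(g_i)=0$ for all $i$ and $\lambda_b(U)=0$, by \eqref{eq:independent}. In particular $U=\lambda_1(U)^q+t\lambda_t(U)^q$. Now \eqref{eq:next} says that $(\lambda_1(U),\lambda_t(U))$ solves the equation \eqref{eq:main} formed with $N-1$ and the elements $\lambda_1(g_i)\in L$. By induction $\lambda_1(g_i)\in B_{N-1}$, and so $g_i\in B_N$ by Lemma \ref{lem:digits}(1).
\end{proof}

\begin{thm}\label{thm:three}
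For every diophantine $D\subseteq K^n$ there are $G,H\in K[\uX,Y]$ such that $D$ is defined by
$$
 \exists Y,U,V\ \big(U^q+tV^q=G(\uX,Y)+H(\uX,Y)U\big).
$$
In particular, $\erk(K)\leq3$.
\end{thm}

\begin{proof}
Take $N$ and $G_0,\dots,G_{r-1}$ from Proposition \ref{prop:coding}, apply Lemma \ref{lem:large} to these polynomials to obtain $R\in K[\uX,Y]$, and put $G=\sum_iR^{iq^N}G_i$ and $H=R^{rq^N}$. The formula holds on $D$ by part (1) of Propositions \ref{prop:coding} and \ref{prop:descent}, and only on $D$ by part (2) of both.
\end{proof}

\begin{cor}\label{cor:intersection}
If $D_1,D_2\subseteq K^n$ are diophantine sets of positive existential rank, then
$\erk_K(D_1\cap D_2)\leq\min\{\erk_K(D_1)+\erk_K(D_2)-1,3\}$.
\end{cor}

\begin{proof}
Combine Corollary \ref{cor:efd} and Theorem \ref{thm:three}.
\end{proof}

\begin{cor}\label{cor:H10}
Let $K$ be an infinite finitely generated field of positive characteristic. No algorithm decides whether a polynomial over $K$ in three variables has a zero in $K^3$.
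\end{cor}

\begin{proof}
For arbitrarily many variables this is known, see \cite{Pheidas91,ES}. The data $q$, $t$, $c$, $\tau$ depend only on $K$, and given these, the construction of $G$ and $H$ (with $n=0$) is algorithmic.
\end{proof}

\section{Families of curves}\label{sect:curves}

\noindent
By Corollary \ref{cor:efd}, a set of existential rank at most $2$ is the set of parameters at which a family of curves has a rational point. This section is devoted to the following result on such families.

\begin{thm}\label{thm:section}
Let $K$ be finitely generated of transcendence degree $d\geq2$ over a perfect field $k_0$ of characteristic $p>0$. Let $X\to\Aff^m_K$ be a morphism of $K$-varieties whose generic fibre has dimension at most $1$. If the image of $X(K)$ contains all $K$-points of a nonempty open subset of $\Aff^m_K$, then the generic fibre has a rational point.
\end{thm}

We begin with three results from the literature. From now on $\ell$ is an odd prime different from $p$.

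\begin{fact}\label{fact:Severi}
Let $\kappa\subseteq\Omega$ be algebraically closed fields. A smooth projective curve of genus at least $2$ over $\Omega$ which is dominated by a curve defined over $\kappa$ is itself defined over $\kappa$.
\end{fact}

This follows from the theorem of de Franchis and Severi that a curve has only finitely many separable quotients of genus at least $2$, see \cite{Kani}, as every quotient is a Frobenius twist of a separable one.

\begin{fact}[Szpiro \cite{Szpiro}]\label{fact:Szpiro}
Let $f\colon\mathcal Y\to C$ be a non-isotrivial semistable fibration of genus $g\geq2$ over a smooth projective curve over an algebraically closed field of characteristic $p$. The degree of $\omega_{\mathcal Y/C}$ on a section of $f$ is bounded explicitly in terms of $g$, the genus of $C$, the number of singular fibres, and the modular inseparability degree $p^e$ of $f$.
\end{fact}

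Here $e$ is maximal such that the stable model is a pullback along the $e$-th power of Frobenius, so that $p^e\leq\deg f_*\omega_{\mathcal Y/C}$.

\begin{fact}[Ambrosi \cite{Ambrosi}]\label{fact:Ambrosi}
Let $T$ be a smooth geometrically connected variety over an infinite finitely generated field $k_1$ of characteristic $p$, let $f\colon\mathcal S\to T$ be smooth and projective, and let $a\in T(k_1)$. If the absolute Galois group of $k_1$, acting through $a$, has the same image as $\pi_1(T)$ in the monodromy representation of $R^2f_*\qq_\ell(1)$, then $\mathcal S_a$ has the same geometric Picard number as the generic fibre.
\end{fact}

Non-smooth curves will be handled by derivations. Below, modules of differentials are taken over $\ff_p$. A regular point $\alpha$ of a variety over a field $E$ is smooth if and only if
\begin{equation}\label{eq:cotangent}
 \Omega^1_E\otimes E(\alpha)\to\Omega^1_{\OO_\alpha}\otimes E(\alpha)
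\end{equation}
is injective \cite[Tag 07E5]{Stacks}.

\begin{lem}\label{lem:derivation}
Let $\partial$ be a derivation of a field $E$, let $Z$ be a regular projective integral curve over $E$, and let $\alpha\in Z$ be a closed point such that $\partial$ does not extend to a derivation $\OO_\alpha\to E(\alpha)$. Then there are a nonconstant function $f$ on a dense open $Z'\subseteq Z$, a finite set $A\subseteq E$ and an integer $N$ with the following property. If $(E',\partial)$ is a differential field extension of $E$, $v$ is a valuation on $E'$, and $e\geq0$ is such that $v(\partial\OO_v)\geq-e$, then for all $P\in Z'(E')$,
$$
 v(f(P))\geq-N\Big(e+\sum_{a\in A}\max\{0,-v(a)\}\Big).
$$
\end{lem}

\begin{proof}
Embed $Z$ in $\PP^n$ and take an affine chart containing $\alpha$. For a polynomial $G$, write $G_i$ for its partial derivatives and $G^\partial$ for the result of applying $\partial$ to its coefficients. By assumption the linear equations $G^\partial(\alpha)+\sum_iG_i(\alpha)\xi_i=0$, for $G$ in the ideal of $Z$, have no common solution in $E(\alpha)$. They form an $E(\alpha)$-vector space, so some $G$ has $G^\partial(\alpha)\neq0$ and $G_i(\alpha)=0$ for all $i$. By Euler's identity this remains true after homogenising $G$.

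Let $\Phi$ be the set of the functions $X_jG_i/G^\partial$ on $Z$. They all vanish at $\alpha$. Let $f$ be a function on $Z$ whose only pole is $\alpha$. For nonzero $\varphi\in\Phi$, the ring $E[1/\varphi,\,\psi/\varphi:\psi\in\Phi]$ is not contained in $\OO_\alpha$, so $f$ is integral over it. Fix an integral equation for each such $\varphi$, let $A$ be the set of coefficients from $E$ that occur, and let $Z'$ be given by removing $\alpha$ and the zeros of $G^\partial$.

Normalise the coordinates of $P$ by $\min_iv(P_i)=0$. From $G^\partial(P)=-\sum_iG_i(P)\partial P_i$ we get $\min_{\varphi\in\Phi}v(\varphi(P))\leq e$. If $\varphi$ attains the minimum, then $1/\varphi$ and all $\psi/\varphi$ have value at least $-e$ at $P$, and the integral equation gives the claim.
\end{proof}

We now set up the proof of Theorem \ref{thm:section}. We may assume that $k_0$ is algebraically closed in $K$. Let $F=K(\uz)$ be the function field of $\Aff^m_K$, and suppose that the generic fibre $X_F$ has no $F$-point. Its reduction is the union of finitely many closed points and finitely many curves $Y$, each of which is open in a regular projective integral curve $\Yb$. We will embed $F$ over $K$ as a relatively algebraically closed subfield of an ultrapower $K^*$ of $K$, in such a way that no $Y$ has a $K^*$-point. For this purpose we may discard those $Y$ for which $F$ is not algebraically closed in $F(Y)$, so that the smooth $\Yb$ are geometrically integral.

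If $\Yb$ is a smooth conic not defined over $K$, then its class $\beta\in\Br(F)$ is not in $\Br(K)=\Br(\PP^m_K)$. By purity \cite{Cesnavicius} there is a prime divisor $\Delta$ of $\PP^m_K$ with $\beta\notin\Br(\OO_\Delta)$. We fix one for each such conic, and after a projective linear change of the coordinates $\uz$ we assume that none of them is the hyperplane at infinity. If $\Yb$ is smooth of genus $g\geq1$, we write $Z=\Yb$ for $g\geq2$, and let $Z$ be the Jacobian of $\Yb$ for $g=1$. If $\Yb$ is not smooth, we fix a non-smooth closed point $\alpha$ and a nonzero element $\theta$ of the kernel of \eqref{eq:cotangent}, with $E=F$.

Let $t_1,\dots,t_d$ be a separating transcendence basis of $K/k_0$, with dual derivations $\delta_1,\dots,\delta_d$. Put $t=t_1$ and $\partial=\delta_1$, and let $k$ be the algebraic closure of $k_0(t_2,\dots,t_d)$ in $K$. Then $k$ is Hilbertian \cite[Theorem 13.4.2]{FJ} and $K/k$ is regular of transcendence degree one. We can arrange the following.
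\begin{enumerate}
\item[(A)] In each $\theta=\sum_j\theta_jdt_j+\sum_i\theta_i'dz_i$, one of $\theta_1,\theta_1',\dots,\theta_m'$ is nonzero.
\item[(B)] If the moduli point of some $Z$ is rational over $k$, then it is rational over $k_0$.
\end{enumerate}
Indeed, every element of $K\setminus k_0$ is a $p^e$-th power of some $a\in K$ with $da\neq0$, and it lies outside $k$ if $\partial a\neq0$. So both conditions hold as soon as $\partial$ avoids finitely many proper subspaces of the space of derivations of $K$. Replacing $t_j$ by $t_j-a_j^pt_1$ for $j\geq2$, with $a_j\in\ff_p[t_1]$, changes $\partial$ into $\delta_1+\sum_{j\geq2}a_j^p\delta_j$, and a suitable choice of the $a_j$ does this.

Places and heights will refer to $K/k$, the height of an element being the degree of its pole divisor. As the $\delta_j$ preserve $k$, there are integers $e_v\geq0$, almost all zero, with $v(\delta_j\OO_v)\geq-e_v$ for all $j$.

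Choose an ultrafilter on $k^{2md}$ containing all separable Hilbert sets, and denote ultrapowers by a star. The class of the identity is a tuple $\ua=(a_{ij})$ in $k^*$, where $i\leq2m$ and $j\leq d$, which is algebraically independent over $k$ and such that $k(\ua)$ is separably closed in $k^*$. Put
$$
 c_i=a_{i1}^p+\sum_{j=2}^da_{ij}^pt_j\quad(1\leq i\leq2m),\qquad z_i=c_i+c_{m+i}t\quad(1\leq i\leq m).
$$
As $k^*$ and $K$ are linearly disjoint over $k$, this embeds $F$ into $K^*$. The field $K(\uc)=F(c_{m+1},\dots,c_{2m})$ is purely transcendental over $F$, so by specialisation
\begin{equation}\label{eq:nopoint}
 X_F(K(\uc))=\emptyset.
\end{equation}
The derivations and the height extend to $K^*$, the latter with values in $\zz^*$. By an {\em internal place} we mean an ultraproduct of places. Let $\Omega$ be an algebraic closure of $k^*$ and $\kappa$ the algebraic closure of $k(\uc)$ in $\Omega$.

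\begin{lem}\label{lem:setup}
\begin{enumerate}
\item The $c_i$ and the $\delta_jc_i$ with $j\geq2$ are algebraically independent over $k$, and $k(\uc)$ is algebraically closed in $k^*$.
\item The elements of finite height in $K^*$ form the field $k^*K$. The fields $F$, $K(\uc)$ and $k^*K$ are algebraically closed in $K^*$.
\item $F\cap\kappa=k$.
\item Every finite separable extension of $F$ inside $\Omega K$ has the form $K'(\uz)$ with $K'/K$ finite separable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\delta_jc_i=a_{ij}^p$, so these $2md$ elements generate $k(\ua^p)$. Hence they are independent, and $k(\uc)$ is separably closed in $k^*$. If $f(\uc)\in k(\uc)$ is a $p$-th power in $k^*$, then $f^{\delta_j}(\uc)+\sum_if_i(\uc)\delta_jc_i=0$ for $j\geq2$. By independence all $f^{\delta_j}$ and $f_i$ vanish, so $f(\uc)$ is a $p$-th power in $k(\uc)$.

(2) The first claim follows by writing elements in a basis of $K/k(t)$, whose coordinates have bounded height if the element has. A root of a polynomial with coefficients of finite height has finite height, so $k^*K$ is algebraically closed in $K^*$. Relative algebraic closedness is preserved under purely transcendental and separable algebraic base change, so $K(\uc)$ is algebraically closed in $k^*K$ by (1). Finally, $F$ is algebraically closed in $K(\uc)$.

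(3) Suppose that $f(\uz)\in F$ lies in $\kappa$, and hence in $K(\uc)\cap\kappa=k(\uc)$. Setting $c_{m+1}=\dots=c_{2m}=0$ shows that $f$ has coefficients in $k$. Then setting $t=0$ shows that $f(\uz)=f(c_1,\dots,c_m)$, so $f$ is constant.

(4) Let $F'$ be such an extension and $k'$ the separable closure of $k$ in $F'$. Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.3]{Jouanolou}, applied successively to the $m$ linear systems spanned by $1,t,z_i$, shows that $k'(\uc)$ is separably closed in $F'(\uc)$. On the other hand $F'(\uc)$ is a separable algebraic extension of $k(\uc)K$ inside $\Omega K$, and thus an extension of constants. So $F'(\uc)=k'K(\uc)$, and $F'=k'K(\uz)$.
\end{proof}

In Lemmas \ref{lem:smooth} to \ref{lem:height} we assume that $Y$ is one of our curves and that $Y(K^*)\neq\emptyset$. By \eqref{eq:nopoint} and Lemma \ref{lem:setup}(2), no point of $Y(K^*)$ is algebraic over $K(\uc)$.

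\begin{lem}\label{lem:smooth}
The curve $\Yb$ is smooth and not defined over $K$.
\end{lem}

\begin{proof}
Suppose that $\Yb$ is the base change of a $K$-curve $Y_0$. Since $Y(F)=\emptyset$, the set $Y_0(K)$ is finite. Then $Y_0(K^*)=Y_0(K)$, so $Y(K^*)=Y(F)=\emptyset$, a contradiction.

Suppose that $\Yb$ is not smooth, and let $P\in Y(K^*)$. The field $K(\uc)$ is stable under $\partial$, and $\Yb$ remains regular and integral over it. The value of $\theta$ on $\partial$ is $\theta_1+\sum_i\theta_i'c_{m+i}$, which is nonzero by (A). So Lemma \ref{lem:derivation} applies with $E=K(\uc)$. Summing its inequality over the internal places shows that $f(P)$ has finite height. Hence $P\in Y(k'K)$ for a finitely generated extension $k'\subseteq k^*$ of $k(\uc)$.

Let $S$ be a normal projective model of $k'/k(\uc)$. Then $S_{K(\uc)}$ is a normal projective model of $k'K/K(\uc)$, and its local rings are stable under $\partial$, as $\partial$ vanishes on $k'$. Lemma \ref{lem:derivation}, applied to its prime divisors with $e=0$, shows that $f(P)$ has no poles. So $f(P)$, and with it $P$, is algebraic over $K(\uc)$, a contradiction.
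\end{proof}

\begin{lem}\label{lem:conic}
The curve $\Yb$ has genus $g\geq1$.
\end{lem}

\begin{proof}
Otherwise it is a conic, with $\beta$ and $\Delta$ as above. Let $E=K(\Delta)$ and let $\mathcal Y$ be a regular projective model of $\Yb$ over $\OO_\Delta$.

The divisor $\Delta$ pulls back to a prime divisor of $\Spec K[\uc]$ with function field $E_1=E(c_{m+1},\dots,c_{2m})$. By Lemma \ref{lem:setup}(3) its equation is not proportional to one over $k$, so $E_1$ is a finite extension of $k(\uc)$. Embed $E_1$ into $\Omega$ over $k(\uc)$ and put $k_1=E_1k^*$. By Lemma \ref{lem:setup}(1), $E_1$ and hence $E$ are separably closed in $k_1$.

The inclusion $K\subseteq E\subseteq k_1$ is a $k_1$-point of a smooth affine model of $K/k$. As $k_1/k^*$ is finite, this point is an ultraproduct of closed points. It therefore gives an internal place $w$, with $K\subseteq\OO_w$ and a homomorphism $\OO_w\to k_1$ extending the inclusions of $K$ and $k^*$. By construction $\OO_w$ dominates $\OO_\Delta$. It is stable under all $\delta_j$, since $w$ is trivial on $K$ and almost all $e_v$ vanish. The images $\zeta_{ij}\in k_1$ of the $md$ elements
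$$
 \delta_1z_i=c_{m+i},\qquad\delta_jz_i=\delta_jc_i+t\delta_jc_{m+i}\quad(j\geq2)
$$
are algebraically independent over $E$ by Lemma \ref{lem:setup}(1).

A point of $Y(K^*)$ extends to a morphism $\Spec\OO_w\to\mathcal Y$. The closed point maps to a point $\eta$ of the special fibre, with $E(\eta)\subseteq k_1$.

Suppose that $\mathcal Y/\OO_\Delta$ is smooth at $\eta$. Then $\beta$ splits over the strict henselisation of $\OO_\Delta$, so it has a Witt residue $\chi\in H^1(E,\qq/\zz)$, which is nonzero because $\beta\notin\Br(\OO_\Delta)$, see \cite[Sections 1.4 and 3.6]{CS}. The component of the special fibre through $\eta$ has multiplicity one and $\beta$ splits over $F(Y)$, so $\chi$ splits over the function field of that component. As the component is normal at $\eta$, also $E(\eta)$ splits $\chi$. This is impossible, since $E$ is separably closed in $k_1$.

So $\mathcal Y/\OO_\Delta$ is not smooth at $\eta$. Both $\OO_\Delta$ and $\OO_\eta$ are local rings of smooth $k_0$-varieties, so the map $\Omega^1_{\OO_\Delta}\otimes E(\eta)\to\Omega^1_{\OO_\eta}\otimes E(\eta)$ kills a nonzero element $\sum_j\mu_jdt_j+\sum_i\mu_i'dz_i$. Evaluating on the derivations $\OO_\eta\to k_1$ induced by the $\delta_j$, we get
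$$
 \mu_j+\sum_i\mu_i'\zeta_{ij}=0\qquad(1\leq j\leq d).
$$
In particular some $\mu_i'$ is nonzero, and the $\zeta_{ij}$ generate an extension of $E(\eta)$ of transcendence degree at most $md-d$. As $E(\eta)/E$ has transcendence degree at most $1$ and $d\geq2$, this contradicts their independence over $E$.
\end{proof}

\begin{lem}\label{lem:nonconstant}
Over $\kappa K$, the curve $Z$ is not dominated by a curve defined over $\kappa$.
\end{lem}

\begin{proof}
Suppose it is. Then its moduli point is rational over $\kappa$: this is Fact \ref{fact:Severi} for $g\geq2$, and for $g=1$ the curve $Z$ is isogenous to a constant one. By Lemma \ref{lem:setup}(3) and (B), $Z$ is geometrically isomorphic to a curve $Z_0$ over a finite extension of $k_0$. Over $\kappa K$ the Jacobian of $Z$ is a quotient of a constant abelian variety, so its $\ell$-torsion is rational over $\kappa K$. By Lemma \ref{lem:setup}(4) it is rational over $K'(\uz)$ for a finite Galois extension $K'/K$. Automorphisms (fixing the origin, if $g=1$) form a finite \'etale group scheme acting faithfully on the $\ell$-torsion. So after enlarging $K'$ we have $Z\cong Z_0$ over $K'(\uz)$, and the resulting descent datum is defined over $K'$. Thus $Z$ is defined over $K$. For $g\geq2$ this contradicts Lemma \ref{lem:smooth}.

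Let $g=1$. A divisor of degree $n>0$ on $\Yb$ gives a finite morphism
\begin{equation}\label{eq:phi}
 \phi\colon\Yb\to Z\quad\text{with}\quad\phi(P+\gamma)=\phi(P)+n\gamma.
\end{equation}
Let $A$ be the $K/k_0$-trace of $Z$. By the Lang--N\'eron theorem \cite{Conrad}, $Z(K)/A(k_0)$ is finitely generated, so $Z(K^*)=Z(K)+A(k_0^*)+nZ(K^*)$. Hence there is $P\in\Yb(K^*)$ with $\phi(P)\in Z(K)+A(k_0^*)$, and $P\in\Yb(k^*K)$ by Lemma \ref{lem:setup}(2). Translating by a point of $A$ over the algebraic closure of the perfect field $k_0^*$, we find a point $P'$ with $\phi(P')\in Z(K)$. It is algebraic over $F$ and defined over a separable algebraic extension of $k^*K$ inside $\Omega K$. As $F$ is algebraically closed in $k^*K$, the point $P'$ is separable over $F$. By Lemma \ref{lem:setup}(4), the torsor $\Yb$ is thus split by $K'(\uz)$ for a finite Galois extension $K'/K$. Since $Z(K'(\uz))=Z(K')$, it is defined over $K$, again contradicting Lemma \ref{lem:smooth}.
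\end{proof}

\begin{lem}\label{lem:height}
The set $Y(K^*)$ contains a point of finite height.
\end{lem}

\begin{proof}
By Lemma \ref{lem:setup}(1), $\uc$ lies in the ultrapower of every separable Hilbert subset of $k^{2m}$. We denote by a subscript $a$ the specialisation of $\uc$ to $a\in k^{2m}$. Under these specialisations, each element of $K(\uc)$ has bounded height.

\textit{Case 1: $g=1$.} We first show that for $a$ in a separable Hilbert set, the map
\begin{equation}\label{eq:specialisation}
 Z(K(\uc))\otimes\qq\to Z_a(K)\otimes\qq
\end{equation}
is surjective. For a suitable power $Q$ of $p$, the curve $Z$ is the generic fibre of a smooth projective elliptic surface over $k(\uc)^{1/Q}$. Spread it out to a smooth projective family over an open subset $T$ of affine space over $k^{1/Q}$, whose rational points we identify with points of $k^{2m}$ by taking $Q$-th powers. The monodromy group in Fact \ref{fact:Ambrosi} is a compact $\ell$-adic Lie group, so its Frattini subgroup is open \cite[Section 10.6]{Serre}. Hence for $a$ in a separable Hilbert set, the absolute Galois group of $k$ maps onto it. If we descend the family and $a$ to a finitely generated field, then the Galois image at $a$ still contains the geometric monodromy group, and so it is the full monodromy group there as well. By Fact \ref{fact:Ambrosi}, the specialisation map on geometric N\'eron--Severi groups is rationally bijective.

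By Lemma \ref{lem:nonconstant} the $\kappa K/\kappa$-trace of $Z$ is zero. The trace of $Z_a$ then vanishes too, since the first Betti numbers of the surface and of its base curve are constant in the family. So the Shioda--Tate formula shows that $Z(\kappa K)\otimes\qq\to Z_a(\overline kK)\otimes\qq$ is surjective. The group $Z(\kappa K)$ is finitely generated, hence defined over a finite normal extension of $k(\uc)$. On a smaller Hilbert set, every automorphism of this extension is compatible with an automorphism of $\overline k/k$. Averaging, every element of $Z_a(K)\otimes\qq$ has a preimage which is purely inseparable over $K(\uc)$. A $p$-power multiple of such a point is rational, which proves that \eqref{eq:specialisation} is surjective.

Let $\gamma_1,\dots,\gamma_s\in Z(K(\uc))$ form a basis of $Z(K(\uc))\otimes\qq$, and let $\phi$ be as in \eqref{eq:phi}. Any $P\in\Yb_a(K)$ can be translated by an integral combination of the $(\gamma_i)_a$ so that $\phi(P)=\sum_ix_i(\gamma_i)_a$ in $Z_a(K)\otimes\qq$ with $0\leq x_i<n$. Then the N\'eron--Tate height of $\phi(P)$ is bounded independently of $a$. So is the height of $P$, because the coefficients of $Z_a$ and $\phi_a$ have bounded height. If $s=0$, it follows that all points of $Y(K^*)$ have finite height. If $s>0$, we obtain a point of finite height in $\Yb(K^*)$, and adding a suitable multiple of $\gamma_1$ moves it into $Y$.

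\textit{Case 2: $g\geq2$, and the moduli point is not rational over $k$.} By Lemma \ref{lem:setup}(3), $\Yb$ is non-isotrivial over $\kappa K/\kappa$. Take a semistable model $f\colon\mathcal Y\to C$ over a finite extension $\kappa(C)$ of $\kappa K$, and sections of $\omega_{\mathcal Y/C}^{\otimes3}\otimes f^*\mathcal M$ embedding the generic fibre, for a line bundle $\mathcal M$ on $C$. For $a$ in a dense open set these data specialise to $\overline k$ with the same numerical invariants. By Fact \ref{fact:Szpiro}, the points of $\Yb_a(K)$ have height bounded independently of $a$. So all points of $Y(K^*)$ have finite height.

\textit{Case 3: $g\geq2$, and the moduli point is rational over $k$.} By (B), over a finite Galois extension $F'/F$ the curve $\Yb$ is isomorphic to a curve $Y_0\subseteq\PP^n$ defined over a finite extension of $k_0$. If the moduli point is algebraic over $\ff_p$, we take $Y_0$ over a finite field $\ff_r$ over which all isomorphisms between conjugates of $Y_0$ are defined. The $r$-power Frobenius of $Y_0$ then descends to an endomorphism $\Psi$ of $\Yb$ over $F$.

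The field $K'=F'K^*$ is an ultraproduct of separable extensions $K(\xi)/K$, where the minimal polynomials of the $\xi$ have bounded degree and height. On these extensions the $\delta_j$ have pole divisors of bounded degree. Indeed, at a place $v$ of $K$ with uniformiser $\varpi$, multiply $\xi$ by the least nonnegative power of $\varpi$ that makes it integral, and let $D_v$ be the discriminant of the result $\xi_v$. The integral closure $\OO'$ of $\OO_v$ lies in $D_v^{-1}\OO_v[\xi_v]$, so $\delta_j\OO'\subseteq\varpi^{-e_v}D_v^{-2}\OO'$, and $\sum_vv(D_v)\deg v$ is bounded.

Choose $P\in Y(K^*)$ whose image $P_0\in Y_0(K')$ has minimal height, and suppose that this height is infinite. Let $e\in\zz^*$ be maximal such that the affine coordinates of $P_0$ are $p^e$-th powers. Taking $p^e$-th roots of coordinates and coefficients gives a $K'$-point $P_1$ on a curve $Y_1$ of genus $g$ over a finite extension of $k_0^*$. Some $\delta_j$ does not kill $P_1$, and so defines a nonzero rational section of the pullback along $P_1$ of the tangent bundle of $Y_1$. Its poles have finite total degree and the tangent bundle has negative degree, so $P_1$ has finite height. This height is nonzero and $e$ is infinite, as the height of $P_0$ is $p^e$ times that of $P_1$.

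Thus $P_1$ is a nonconstant point of $Y_1$ over $\Omega F'$, which is the function field of a curve defined over $\kappa$. By Fact \ref{fact:Severi}, the moduli point of $Y_1$ is rational over $k_0^*\cap\kappa$. By Lemma \ref{lem:setup}(1) this is a perfect subfield of $k(\uc)$, so it equals $k_0$. Each coordinate $x\in k_0$ of the moduli point of $Y_0$ therefore satisfies $x=y^{p^e}$ for some $y\in k_0$. Since $e$ is infinite, $x=y^{p^i}$ for infinitely many integers $i$, so $x$ is algebraic over $\ff_p$.

So $\Psi$ is available, and as $e$ is infinite, $P=\Psi(P')$ for some $P'\in\Yb(K')$. This point is unique, hence Galois invariant, hence in $\Yb(K^*)$. Its height is smaller than that of $P$ but still infinite, so $P'\in Y(K^*)$. This contradicts the choice of $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:section}]
By hypothesis and {\L}o\'s's theorem, $X_F(K^*)\neq\emptyset$. As $F$ is algebraically closed in $K^*$ and $X_F(F)=\emptyset$, one of our curves $Y$ has a $K^*$-point. By Lemmas \ref{lem:smooth}, \ref{lem:conic} and \ref{lem:height}, $\Yb$ is smooth of positive genus and there is $P\in Y(k^*K)$. Since $P$ is not algebraic over $K(\uc)$, it defines a dominant rational map $S_{\kappa K}\dashrightarrow\Yb_{\kappa K}$ for some integral $\kappa$-variety $S$. Its restriction to a suitable curve in $S$ is still dominant. In particular $\Yb$ has a $\kappa K$-point, so $\Yb\cong Z$ over $\kappa K$, and we have a contradiction to Lemma \ref{lem:nonconstant}.
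\end{proof}

\section{Lower bounds}\label{sect:lower}

\noindent
Let $K$ be a function field of characteristic $p>0$, and recall that $\ell\neq p$ is an odd prime. Our lower bounds come from the set
$$
 D_0=\{(a,b)\in K^2:\ b=y^\ell+aw^\ell\text{ for some }y,w\in K\}.
$$

\begin{lem}\label{lem:two}
The complement of $D_0$ in $K^2$ is Zariski-dense, and $\erk_K(D_0)=2$. In particular, $\erk(K)\in\{2,3\}$.
\end{lem}

\begin{proof}
If $v$ is a place with $v(a)=1$ and $v(b)=2$, then $(a,b)\notin D_0$, which gives the first claim. A diophantine set of essential fibre dimension zero is thin or contains the $K$-points of a nonempty open set \cite[Corollary 8.5]{DDF}. Now $K$ is Hilbertian and imperfect, and $D_0$ is the image of $K^3$ under a morphism with geometrically integral generic fibre, so $D_0$ is not thin \cite[Lemmas 8.3 and 8.9]{DDF}. Hence $\efd_K(D_0)\geq1$, and $\erk_K(D_0)=2$ by Corollary \ref{cor:efd}. The last claim now follows from Theorem \ref{thm:three}.
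\end{proof}

\begin{prop}\label{prop:product}
If $K$ is finitely generated of transcendence degree at least $2$ over a perfect field, then $\erk_K(D_0\times D_0)=3$.
\end{prop}

\begin{proof}
Otherwise, by Theorem \ref{thm:three} and Corollary \ref{cor:efd}, $D_0\times D_0$ is the image of $X(K)$ under a morphism $X\to\Aff^4_K$ with fibres of dimension at most $1$. Let $M=K(a_1,b_1,a_2,b_2)$ be the function field of $\Aff^4_K$, and let $C_i$ be the smooth projective plane curve over $M$ with affine equation $y_i^\ell+a_iw_i^\ell=b_i$. Pull $X$ back to the affine space with coordinates $a_1,y_1,w_1,a_2,y_2,w_2$, whose function field is $M(C_1\times C_2)$. By Theorem \ref{thm:section}, the generic fibre $X_M$ has a point over this field, and hence over a subfield $M'$ of transcendence degree at most $1$ over $M$.

We claim that $X_M$ has a point over $M(C_1)$ or $M(C_2)$. If $M'$ is algebraic over one of these fields, then it is contained in it. Otherwise $M'=M(\Gamma)$ for a regular projective geometrically integral curve $\Gamma$, and we have finite morphisms $C_1\to\Gamma$ over $M(C_2)$ and $C_2\to\Gamma$ over $M(C_1)$. They are flat, as $\Gamma$ stays regular over these separable extensions, so $\Gamma$ is smooth. They also embed the Galois module $H^1(\Gamma_{\overline M},\qq_\ell)$ into both $H^1((C_1)_{\overline M},\qq_\ell)$ and $H^1((C_2)_{\overline M},\qq_\ell)$.

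The absolute Galois group of $\overline{K(a_2,b_2)}(a_1,b_1)$ acts trivially on the cohomology of $C_2$. On that of $C_1$ it acts through the full group $\mu_\ell^2$ of diagonal automorphisms of the Fermat curve. This action has no nonzero invariants, because the quotient curve is a line. Thus $\Gamma$ is a conic. It has a point over $M(C_1\times C_2)$, an extension of $M(w_1,w_2)$ of odd degree $\ell^2$, so $\Gamma\cong\PP^1_M$. Then $X_M$ even has an $M$-point, and the claim is proved.

By symmetry, assume that $X_M$ has a point over $M(C_1)=K(a_1,y_1,w_1,a_2,b_2)$. Specialising, we see that $D_0$ contains all $K$-points $(a_2,b_2)$ of a nonempty open set. This contradicts Lemma \ref{lem:two}.
\end{proof}

\begin{thm}\label{thm:exact}
Let $K$ be finitely generated of transcendence degree at least $2$ over a perfect field of characteristic $p>0$. Then $\erk(K)=3$. For all $r_1,r_2\in\{1,2,3\}$ there are $n$ and diophantine sets $D_1,D_2\subseteq K^n$ with $\erk_K(D_i)=r_i$ and
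$$
 \erk_K(D_1\cap D_2)=\min\{r_1+r_2-1,3\}.
$$
\end{thm}

\begin{proof}
The sets $E_1=K\pow p$, $E_2=D_0$ and $E_3=D_0\times D_0$ have existential rank $1$, $2$ and $3$, so $\erk(K)=3$ by Theorem \ref{thm:three}. If $E_{r_i}\subseteq K^{n_i}$, put $D_1=E_{r_1}\times K^{n_2}$ and $D_2=K^{n_1}\times E_{r_2}$. Substituting constants for variables does not increase the rank. So $D_i$ has rank $r_i$, and $D_1\cap D_2=E_{r_1}\times E_{r_2}$ has rank at least $\max\{r_1,r_2\}$. This matches the upper bound of Corollary \ref{cor:intersection} unless $r_1=r_2=2$, and in that case $D_1\cap D_2=E_3$.
\end{proof}

\section{Global function fields}\label{sect:global}

\noindent
Theorem \ref{thm:section} does not extend to transcendence degree one in general: by Tsen's theorem, every conic over $\overline\ff_p(t)$ has a rational point. For global function fields one can use computability instead, at the price of a conjecture.

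\begin{thm}\label{thm:global}
Let $K$ be a global function field. Assume that the Tate--Shafarevich group of every elliptic curve over every finite extension of $K$ is finite. Then $\erk(K)=3$.
\end{thm}

\begin{proof}
The valuation ring of a place $v$ and the relation $\{(x,x^{p^e}):x\in K,e\geq0\}$ are diophantine over $K$, see \cite{Shlapentokh,Eisentraeger}. Multiplication of natural numbers is positive-existentially definable from addition and the relation $\{(n,p^en):n,e\geq0\}$ by \cite{Pheidas87}. Hence $\{x\in K^\times:v(x)\in A\}$ is diophantine for every recursively enumerable $A\subseteq\zz_{\geq0}$, and so some diophantine set is not recursive. By Theorem \ref{thm:three}, it suffices to show that sets of existential rank at most $2$ are recursive.

By Corollary \ref{cor:efd}, after decomposing and normalising a fibre, we have to decide whether a given regular projective integral curve $Z$ over $K$ has a $K$-point outside a given finite set. Note that there are only finitely many points of bounded height.

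If $Z$ is not smooth, then by \eqref{eq:cotangent} Lemma \ref{lem:derivation} applies to any nonzero derivation of $K$. The data in its proof can be found by search, and yield a computable bound on the height of points. So let $Z$ be smooth. We may assume it to be geometrically integral, of genus $g$, as otherwise it has no $K$-point. For $g=0$ we use the Hasse principle. If $g\geq2$ and $Z$ is not isotrivial, Fact \ref{fact:Szpiro} gives a computable height bound. If $g\geq2$ and $Z$ is isotrivial, the argument in Case 3 of Lemma \ref{lem:height} shows that every $K$-point above a computable height is the image of another $K$-point under $\Psi$, which multiplies heights by $r$. This bounds the least height of a point outside the given set.

Finally let $g=1$, with Jacobian $E$, and find a finite Galois extension $K'/K$ with a point in $Z(K')$. By our assumption, $\ell$-power descent determines the rank of $E(K')$, and a search using heights then gives generators. This describes $Z(K')$ as a torsor under a finitely generated abelian group with explicit Galois action, and its fixed set $Z(K)$ is found by linear algebra over $\zz$.
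\end{proof}

Lemma \ref{lem:two} and Theorems \ref{thm:exact} and \ref{thm:global} leave the following open.

\begin{ques}
Is $\erk(K)=3$ for every function field $K$ of positive characteristic, for instance for $K=\overline\ff_p(t)$? Can this be shown unconditionally for $K=\ff_p(t)$?
\end{ques}

\end{document}
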